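\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\Sp}{\mathbb S}
\newcommand{\DD}{\mathbb D}
\newcommand{\kk}{\mathbf k}
\newcommand{\W}{\mathcal W}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\rhom}{\mathrm R\mathcal Hom}
\DeclareMathOperator{\ms}{SS}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Int}{Int}

\begin{document}

\begin{center}
\rule{15cm}{1.5pt}\vspace{.6cm}

{\Large\bf Alexandrov Reflection for Immersed Hypersurfaces\\[2mm] up to Legendrian Isotopy}

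\vspace{.4cm}\rule{15cm}{1.5pt}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that a closed immersed hypersurface of constant mean curvature in $\HH^{n+1}$ or $\RR^{n+1}$ is a round sphere if and only if its lift to the unit tangent bundle is Legendrian isotopic to the lift of an embedded hypersurface. The same holds for elliptic Weingarten hypersurfaces. No convexity is assumed, and the hypersurface is not assumed to bound an immersed domain. In the proof the enclosed domain is replaced by a complex of sheaves, and the inclusion of the reflected cap is replaced by a morphism. Such complexes persist under Legendrian isotopies, and also through all generic direct self-tangencies except those of index one. In the same generality we obtain the Bernstein theorem, the Delaunay theorem and a general symmetry theorem for properly immersed hypersurfaces in $\HH^{n+1}$.
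\end{abstract}

\section{Introduction}

In \cite{BEQ}, building on \cite{EGM}, Bonini, Espinar and Qing found a way to apply the Alexandrov reflection method to certain hypersurfaces $\phi:M^n\to\HH^{n+1}$ that are only immersed. They let $\phi$ move by the normal flow
\begin{equation}\label{flow}
\phi_t=\phi\cosh t+\eta\sinh t,
\end{equation}
where $\eta$ is the unit normal. If $\phi$ is uniformly horospherically convex, with injective Gauss map and smooth boundary at infinity, then $\phi_t$ is eventually embedded. Since the normal flow takes elliptic Weingarten equations to elliptic Weingarten equations, Alexandrov, Bernstein and Delaunay type theorems follow (see also \cite{BQZ}). This raises a basic question: which immersed hypersurfaces can be reflected?

Not all of them can. Alexandrov \cite{A} proved that a closed embedded hypersurface of constant mean curvature is round, and Hopf \cite{Ho} proved the same for immersed $2$-spheres. But there are the immersed tori of Wente \cite{We}, the surfaces of higher genus of Kapouleas \cite{Ka}, and the immersed $n$-spheres of Hsiang \cite{Hs} for every $n\ge3$. Alexandrov's argument does extend to hypersurfaces that bound an immersed domain, now called Alexandrov embedded, and some curvature conditions produce such a domain \cite{Gr,YZ}. This is how Yau's problem on immersed hypersurfaces of constant scalar curvature was recently solved (see \cite{YZ}, and \cite{Li} for another proof). The method has also been extended to certain varifolds \cite{HHW}.

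Our starting point is that the normal flow is the geodesic flow of the unit tangent bundle, which is a contact flow. It moves the \emph{Legendrian lift} $\hat\phi=(\phi,\eta)$ by a Legendrian isotopy. We will show that any Legendrian isotopy serves the same purpose, although a general one destroys the equation. Throughout, $X$ stands for $\HH^{n+1}$ or $\RR^{n+1}$ with $n\ge2$. A \emph{hypersurface} is a smooth proper immersion $\phi:M^n\to X$ of a connected manifold without boundary, together with a unit normal field $\eta$. Elliptic Weingarten equations are defined in Section \ref{sec:equations}; constant mean curvature is the main example.

\begin{theorem}\label{main}
Suppose that $\phi:M^n\to X$ is a closed elliptic Weingarten hypersurface. Then $\phi$ is a round sphere if and only if its Legendrian lift is Legendrian isotopic to the lift of a closed embedded hypersurface.
\end{theorem}

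The lift $\hat\phi$ is an embedding unless two sheets of $\phi$ are tangent with the same normal. Following Arnold \cite{Ar}, this is called a \emph{direct self-tangency}. During a Legendrian isotopy the hypersurface may cross itself, pass through multiple points and tangencies with opposite normals, and even become singular. For instance, one may push the two poles of a sphere inward until they pass through each other. The result has winding number $1$ about some points and $-1$ about others, so it is not Alexandrov embedded.

Theorem \ref{main} says that the examples of Wente, Kapouleas and Hsiang all need direct self-tangencies in order to be unfolded. Legendrian isotopy cannot be weakened to regular homotopy: by Smale \cite{Sm}, Hsiang's $6$-spheres in $\RR^7$ are regularly homotopic to the round one. However, most direct self-tangencies turn out to be harmless. At a generic one the double locus undergoes a surgery of some index $j\in\{0,\dots,n\}$ (cf. Definition \ref{def:passage}), and only the value $j=1$ matters.

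\begin{theorem}\label{index}
Suppose that $\phi:M^n\to X$ is a closed elliptic Weingarten hypersurface other than a round sphere. Then every regular homotopy from an embedding to $\phi$ has a direct self-tangency at some time. If its direct self-tangencies are generic, then at least one of them has index one.
\end{theorem}

We therefore call $\phi$ a \emph{folding} of $\phi_0$ if it is obtained from $\phi_0$ by finitely many Legendrian isotopies and passages through direct self-tangencies of index different from one. For noncompact hypersurfaces the isotopies are required to move points by a bounded distance, as the normal flow does (cf. Definition \ref{def:isotopy}). We have the following Bernstein theorem, due to do Carmo and Lawson \cite{dCL} for embedded hypersurfaces of constant mean curvature.

\begin{theorem}\label{bernstein}
Suppose that $\phi:M^n\to\HH^{n+1}$ is an elliptic Weingarten hypersurface and a folding of an embedded hypersurface. If $\partial_\infty\phi(M)$ is a single point, then $\phi$ is a horosphere.
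\end{theorem}

The symmetry theorem of Levitt and Rosenberg \cite{LR} extends in the same way.

\begin{theorem}\label{symmetry}
Suppose that $\phi:M^n\to\HH^{n+1}$ is an elliptic Weingarten hypersurface and a folding of an embedded hypersurface. If $\partial_\infty\phi(M)$ is a nonempty proper subset of $\partial_\infty P$ for a totally geodesic hyperplane $P$, then $\phi(M)$ is symmetric about $P$. In particular, if $\partial_\infty\phi(M)$ consists of two points, then $\phi(M)$ is rotationally symmetric about the geodesic joining them.
\end{theorem}

In none of these statements does the embedded hypersurface satisfy any equation. Its only role is to supply a substitute for the enclosed domain, which we call a \emph{sheaf filling} (cf. Definition \ref{def:filling}). This is a complex of sheaves $F$ on $X$ that jumps across each sheet of $\phi$ as the constant sheaf on a closed domain does. All of the theorems above come from the next one.

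\begin{theorem}\label{general}
Suppose that $\phi:M^n\to X$ is an elliptic Weingarten hypersurface with a sheaf filling $F$.
\begin{itemize}
\item[(a)] If $\supp F$ is compact, then $\phi$ is a round sphere.
\item[(b)] If $X=\HH^{n+1}$, $M$ is noncompact and $\partial_\infty\supp F$ is a single point, then $\phi$ is a horosphere.
\item[(c)] If $X=\HH^{n+1}$, $M$ is noncompact and $\partial_\infty\supp F\subset\partial_\infty P$ for a totally geodesic hyperplane $P$, then $\hat\phi(M)$ is invariant under the reflection in $P$.
\end{itemize}
\end{theorem}

Immersed domains give sheaf fillings, and so do horospherical support functions (cf. Section \ref{sec:domains}). Thus Theorem \ref{general} treats Alexandrov embedded hypersurfaces and the hypersurfaces of \cite{BEQ} by a single argument.

Let us describe this argument. Classically one moves a hyperplane $P_t$ as long as the reflected cap stays inside the enclosed domain. Here the inclusion becomes a morphism from $F$ to its mirror image, defined on a half-space and equal to the identity on $P_t$. The reflected cap may cross the hypersurface, and may be tangent to it many times. The obstruction to continuing the morphism is a cohomology class of degree one. The key observation is that a tangency contributes only in degrees two and higher, unless one sheet lies on one side of the other and their normals agree. That is exactly the situation in which the maximum principle applies.

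Our tools are the microlocal sheaf theory of Kashiwara and Schapira \cite{KS} and the quantization theorem of Guillermou, Kashiwara and Schapira \cite{GKS}. The use of sheaves as Legendrian invariants comes from \cite{GKS,STZ}, and propagation in a limited range of degrees is in the spirit of \cite{KMS}. To our knowledge these ideas have not previously been combined with the method of moving planes.

Here is the plan. Section \ref{sec:local} collects the facts we need on microsupports and introduces sheaf fillings. In Section \ref{sec:global} we construct sheaf fillings, show that they persist under foldings, and prove a reflection theorem that involves no equation. In Section \ref{sec:elliptic} we add the maximum principle and prove the theorems stated above.

\section{Local Theory}\label{sec:local}

In this section we fix notation, recall what we use from \cite{KS}, and describe sheaf fillings near a point. A convenient summary of the background is \cite[Section 1]{GKS}.

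\subsection{Legendrian Lifts and Microsupports}

Let $\phi:M\to X$ be a hypersurface. Its principal curvatures are defined by $\nabla_{e_i}\eta=-\kappa_ie_i$, so that they are positive for a sphere with the inner normal. We write $L_\phi=\hat\phi(M)$ for the image of the Legendrian lift in the unit tangent bundle $SX$, and
$$
\Lambda_\phi=\{(\phi(q),\,c\langle\eta(q),\cdot\rangle):q\in M,\ c>0\}\subset T^*X .
$$
If $\hat\phi$ is injective, then $\Lambda_\phi$ is a connected conic Lagrangian submanifold. The \emph{sheet} at $q\in M$ is the image of a small neighborhood of $q$. It divides a small ball about $\phi(q)$ into two sides, and $Z_q$ denotes the closed side into which $\eta$ points. For $A\subset\HH^{n+1}$, the set of its accumulation points in the sphere at infinity $\Sp^n$ is $\partial_\infty A$.

We use the field $\kk=\mathbb Z/2$. For a manifold $Y$, let $D^b(Y)$ be the bounded derived category of sheaves of $\kk$-vector spaces. If $A\subset Y$ is locally closed and $E$ is a bounded complex of vector spaces, then $E_A$ is the constant complex on $A$ extended by zero. For $F\in D^b(Y)$ we put $F_A=F\otimes\kk_A$. The microsupport $\ms(F)$ is a closed conic subset of $T^*Y$, and $0$ denotes the zero section. We need the following facts.

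\begin{itemize}
\item[(S1)] \cite[\S\S5.1, 5.3] If $d\psi(x)\notin\ms(F)$, then $(\RG_{\{\psi\ge\psi(x)\}}F)_x=0$. In a distinguished triangle, the microsupport of each term lies in the union of those of the other two. If $0$ is a regular value of $\psi$, the nonzero covectors in $\ms(\kk_{\{\psi\ge0\}})$ are the positive multiples of $d\psi$ along $\{\psi=0\}$. Those in $\ms(\kk_{\{\psi>0\}})$ are the negative multiples.

\item[(S2)] \cite[Propositions 5.4.5 and 2.7.8] The microsupport of a pull-back by a submersion is the pull-back of the microsupport. Conversely, if $I$ is a contractible manifold and $F\in D^b(Y\times I)$ has microsupport in $T^*Y\times0$, then $F$ is a pull-back from $Y$. In particular, a complex on a ball with microsupport in $0$ is constant.

\item[(S3)] \cite[Proposition 5.4.14] If $\ms(F)\cap(-\ms(G))\subset0$, then $\ms(F\otimes G)\subset\ms(F)+\ms(G)$. If $\ms(F)\cap\ms(G)\subset0$, then
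$$\ms(\rhom(G,F))\subset\ms(F)-\ms(G).$$
If in addition $G=\kk_S$ for a closed domain $S$ with smooth boundary, then $\rhom(\kk_S,F)\cong F_{\Int S}$.

\item[(S4)] \cite[Proposition 6.6.1] Let $N=\{\psi=0\}$ be a regular level set, $x\in N$ and $\xi=d\psi(x)$. If $\ms(F)\subset T_N^*Y$ near $\xi$, then $F$ is microlocally isomorphic at $\xi$ to $V_N$, where $V=(\RG_{\{\psi\ge0\}}F)_x$. Thus $\xi\notin\ms(F)$ if $V=0$. The complex $F$ is \emph{simple} at $\xi$ when $V$ has total dimension one.

\item[(S5)] \cite[\S7.5]{KS} Simplicity is defined along any conic Lagrangian submanifold $\Lambda$ containing $\ms(F)\setminus0$. If $\Lambda$ is connected and $F$ is simple at one point, then it is simple at every point. Suppose that a submanifold $Y'$ is non-characteristic for $F$, that $T^*Y|_{Y'}$ is transversal to $\Lambda$, and that $\Lambda|_{Y'}$ embeds in $T^*Y'$. Then $F$ is simple at a point of $\Lambda|_{Y'}$ if and only if $F|_{Y'}$ is simple at its image.
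\end{itemize}
All section and proposition numbers in this list refer to \cite{KS}.

\subsection{Sheaf Fillings}

\begin{definition}\label{def:filling}
A sheaf filling of a hypersurface $\phi:M\to X$ is a complex $F\in D^b(X)$ such that every $x\in X$ has a neighborhood $B$ on which there is a distinguished triangle
\begin{equation}\label{triangle}
\bigoplus_{q\in\phi^{-1}(x)}\kk_{Z_q}\longrightarrow F|_B\longrightarrow E_B\xrightarrow{\ +1\ },
\end{equation}
where $E$ is a bounded complex of vector spaces, which may depend on $x$.
\end{definition}

The sum is finite because $\phi$ is proper. By (S1) we have $\ms(F)\subset\Lambda_\phi\cup0$, and $F$ is locally constant off $\phi(M)$. The model is $F=\kk_W$ for a closed domain $W$ with inner normal $\eta$. Our first lemma singles out one sheet, however many others pass through the same point.

\begin{lemma}\label{lem:isolate}
Suppose that $F$ is a sheaf filling of $\phi$, and let $q\in M$ and $Z=Z_q$. Then on a neighborhood $B$ of $\phi(q)$ there are morphisms
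$$
\kk_Z\xrightarrow{\ \iota\ }F|_B\xrightarrow{\ \pi\ }\kk_{B\setminus Z}[1]
$$
whose composition is the connecting morphism $\delta_Z$ of the sequence $0\to\kk_{B\setminus Z}\to\kk_B\to\kk_Z\to0$. In particular $\phi(M)\subset\supp F$.
\end{lemma}

\begin{proof}
Shrink $B$ in \eqref{triangle} to a coordinate ball in which $Z$ is a half-ball, and let $\iota$ be the component of the first arrow at $q$. Since $\RG(B;\kk_{B\setminus Z})=0$, every morphism from a constant complex to $\kk_{B\setminus Z}[1]$ vanishes. Hence the morphism that equals $\delta_Z$ on the summand $\kk_Z$, and zero on the other summands, extends to $F|_B$. This is $\pi$. The sequence does not split on any neighborhood of $\phi(q)$, so $F$ does not vanish on any such neighborhood.
\end{proof}

The choice of the normal is immaterial.

\begin{lemma}\label{lem:dual}
Suppose that $F$ is a sheaf filling of $\phi$ with the normal $\eta$. Then $\rhom(F,\kk_X)[1]$ is a sheaf filling of $\phi$ with the normal $-\eta$, and its support lies in $\supp F$.
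\end{lemma}

\begin{proof}
Put $F^*=\rhom(F,\kk_X)$ and $Z_q'=B\setminus\Int Z_q$. The dual of \eqref{triangle} on a ball $B$ is a triangle
$$
E'_B\longrightarrow F^*|_B\xrightarrow{\ v\ }\bigoplus\kk_{\Int Z_q}\longrightarrow E'_B[1].
$$
Consider the connecting morphisms $\kk_{Z_q'}[-1]\to\kk_{\Int Z_q}$, whose cones are $\kk_B$. Their compositions with the last arrow vanish near $x$, because $(\RG_{Z'_q}E'_B)_x=0$. After shrinking $B$ they therefore lift to a morphism $u:\bigoplus\kk_{Z'_q}[-1]\to F^*|_B$. The cones of $v$ and of $v\circ u$ are constant. By the octahedral axiom, so is the cone of $u$.
\end{proof}

When there are no direct self-tangencies, sheaf fillings can be recognized from their microsupport. Write $\xi_q=\langle\eta(q),\cdot\rangle$ and $\mu_q(F)=(\RG_{Z_q}F)_{\phi(q)}$.

\begin{proposition}\label{prop:simple}
Suppose that $\hat\phi$ is injective. Then every sheaf filling of $\phi$ is simple along $\Lambda_\phi$. Conversely, if $F$ is locally bounded, $\ms(F)\subset\Lambda_\phi\cup0$, and $F$ is simple at some point of $\Lambda_\phi$, then a shift of $F$ is a sheaf filling of $\phi$.
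\end{proposition}

\begin{proof}
The covectors $\xi_q$ with $q\in\phi^{-1}(x)$ are distinct. Applying $\mu_q$ to \eqref{triangle} and using (S1) gives $\mu_q(F)\cong\mu_q(\kk_{Z_q})=\kk$. This is the first assertion.

For the converse, (S5) gives $\mu_q(F)\cong\kk[-d(q)]$ for every $q$, with some integer $d(q)$. Since $\RG_{Z_q}F=\rhom(\kk_{Z_q},F)$, a generator is a morphism $\kk_{Z_q}[-d(q)]\to F$, defined near $\phi(q)$, that induces an isomorphism on $\mu_q$. Let $C$ be the cone of the sum of these morphisms over $q\in\phi^{-1}(x)$. Then $\ms(C)\subset\Lambda_\phi\cup0$, and $\mu_q(C)=0$ for each such $q$. By (S4), $\ms(C)$ has no nonzero covector over $x$. Being closed and conic, it has none over a neighborhood of $x$, so $C$ is constant near $x$.

The resulting triangle shows that $d$ is locally constant on $M$, hence constant. After a shift, $d=0$ and we have \eqref{triangle}. Finally, by \eqref{triangle} the sheaves $H^j(F)$ with $j\ne-1,0$ are locally constant on $X$. So $F$ is bounded.
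\end{proof}

\section{Global Theory}\label{sec:global}

This section answers three questions:
\begin{itemize}
\item Which familiar hypersurfaces have sheaf fillings?
\item Under which deformations do sheaf fillings persist?
\item What remains of the moving plane argument for a sheaf filling?
\end{itemize}
No curvature equation is used until Section \ref{sec:elliptic}.

\subsection{Immersed Domains vs Sheaf Fillings}\label{sec:domains}

\begin{lemma}\label{lem:domain}
Suppose that $\phi$ extends to a proper immersion $j:W^{n+1}\to X$ with $\partial W=M$, and that $\eta$ points into $W$. Then $j_*\kk_W$ is a sheaf filling of $\phi$, and so is the cone of $\kk_X\to j_*\kk_W$.
\end{lemma}

\begin{proof}
Over a small ball $B$ about $x$, the sheaf $j_*\kk_W$ is the direct sum of the $\kk_{Z_q}$ with $q\in\phi^{-1}(x)$, and of one copy of $\kk_B$ for each interior preimage of $x$. By the octahedral axiom, passing to the cone changes only the term $E_B$ in \eqref{triangle}.
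\end{proof}

So a closed Alexandrov embedded hypersurface has a sheaf filling with compact support. The second filling in Lemma \ref{lem:domain} is the one suited to horospherical convexity.

We recall the construction of \cite{EGM}, for $n\ge3$, in the hyperboloid model. Let $g=e^{2\rho}g_{\Sp^n}$ be a metric on a domain $\Omega\subset\Sp^n$ whose Schouten tensor has eigenvalues $\lambda_i<\frac12$, and put
\begin{equation}\label{epstein}
\phi_t(x)=\frac{e^{\rho+t}}2\Big(1+e^{-2\rho-2t}(1+|\nabla\rho|^2)\Big)(1,x)+e^{-\rho-t}(0,-x+\nabla\rho).
\end{equation}
Then $\phi=\phi_0:\Omega\to\HH^{n+1}$ is an immersion with normal flow $\phi_t$, and
\begin{equation}\label{relation}
\phi+\eta=e^\rho(1,x),\qquad\kappa_i<1,\qquad\lambda_i=\frac12-\frac1{1-\kappa_i}.
\end{equation}

\begin{proposition}\label{prop:support}
Suppose in addition that $\rho\to+\infty$ at $\partial\Omega$. Then $\phi$ is proper and has a sheaf filling $F$ with $\partial_\infty\supp F\subset\Sp^n\setminus\Omega$.
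\end{proposition}

\begin{proof}
The map $j(x,t)=\phi_t(x)$ is an immersion of $W=\Omega\times[0,\infty)$, since $\cosh t-\kappa_i\sinh t>0$. If $j(x,t)=y=(y_0,y')$, then pairing \eqref{flow} with $\phi+\eta$ gives
\begin{equation}\label{horo}
e^{\rho(x)+t}(y_0-y'\cdot x)=1 .
\end{equation}
For $y$ in a compact set this bounds $\rho(x)+t$ from above. As $\rho$ is proper and bounded below, $j$ is proper. Let $F$ be the cone of $\kk_X\to j_*\kk_W$. Its stalk vanishes at every point with exactly one preimage.

Fix $x_0\in\Omega$. If $y\to x_0$, then \eqref{horo} forces the preimages $(x,t)$ of $y$ to satisfy $x\to x_0$, and hence $t\to\infty$. In the Poincar\'e ball, with $r=e^{-t}$, the map $j$ is smooth up to $r=0$ and equals $(1-2re^{-\rho})x+O(r^2)$ by \eqref{epstein}. It therefore maps a neighborhood of $(x_0,0)$ diffeomorphically onto a neighborhood of $x_0$ in the closed ball. So all $y$ near $x_0$ have exactly one preimage.
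\end{proof}

The admissible hypersurfaces of \cite{BEQ} are of this form. As noted there, $\rho\to+\infty$ follows for them from \cite[Proposition 8.1]{CHY}.

\subsection{Legendrian Isotopies}

\begin{definition}\label{def:isotopy}
Two hypersurfaces $\phi_0,\phi_1$ with injective lifts are Legendrian isotopic if there is a contact isotopy $(\Psi_s)_{0\le s\le1}$ of $SX$, with $\Psi_0=\mathrm{id}$ and $\Psi_1(L_{\phi_0})=L_{\phi_1}$, that moves base points by a uniformly bounded distance.
\end{definition}

A compactly supported isotopy of embedded Legendrian submanifolds extends to a compactly supported contact isotopy (cf. \cite[Theorem 2.6.2]{Ge}). For closed hypersurfaces, Definition \ref{def:isotopy} is therefore the usual notion. Intermediate Legendrians need not project to immersions.

We identify $SX$ with the unit cotangent bundle. A contact isotopy then lifts to a homogeneous Hamiltonian isotopy of $T^*X\setminus0$, again written $\Psi_s$, with Hamiltonian $h_s$. After reparametrizing, we may assume that $s$ ranges over an open interval $I\supset[0,1]$. We use the quantization theorem in the following form, obtained by composing its kernel with $F_0$.

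\begin{theorem}[{\cite[Section 3]{GKS}}]\label{gks}
For every $F_0\in D^b(X)$ there is a locally bounded complex $\widetilde F$ on $X\times I$ with $\widetilde F|_{s=0}\cong F_0$ and
$$
\ms(\widetilde F)\setminus0\ \subset\ \{(\Psi_s(\xi),\,s,\,-h_s(\Psi_s(\xi))):\xi\in\ms(F_0)\setminus0,\ s\in I\}.
$$
\end{theorem}

\begin{proposition}\label{prop:isotopy}
Suppose that $\phi_0$ and $\phi_1$ are Legendrian isotopic and that $\phi_0$ has a sheaf filling $F_0$. Then $\phi_1$ has a sheaf filling supported within a bounded distance of $\supp F_0$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:simple}, $F_0$ is simple along $\Lambda_{\phi_0}$. The set $\widetilde\Lambda$ on the right in Theorem \ref{gks} is then a connected conic Lagrangian submanifold, and each slice $X\times\{s\}$ satisfies the hypotheses of (S5). So $\widetilde F$ is simple along $\widetilde\Lambda$. Its restriction $F_1$ to $s=1$ has microsupport in $\Lambda_{\phi_1}\cup0$ and is simple. By Proposition \ref{prop:simple}, a shift of $F_1$ is a sheaf filling of $\phi_1$.

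Let $d$ bound the displacement of base points, and let $B$ be a ball at distance greater than $d$ from $\supp F_0$. Then $\widetilde\Lambda$ has no point over $B\times I$. So $\widetilde F$ is constant there, and it vanishes at $s=0$.
\end{proof}

\subsection{Direct Self-Tangencies}

\begin{definition}\label{def:passage}
Let $(\phi_\lambda)_{-1\le\lambda\le1}$ be a regular homotopy of hypersurfaces, constant outside a compact subset of $M$. We call it a passage through a direct self-tangency of index $j$ if the following hold.
\begin{itemize}
\item The lifts are injective, except that $\hat\phi_0(q_1)=\hat\phi_0(q_2)$ for a single pair $q_1\ne q_2$. No third sheet of $\phi_0$ passes through $\phi_0(q_1)$.
\item In coordinates $(u,s)\in\RR^n\times\RR$ centered at that point, the two sheets are graphs $s=g_i(u,\lambda)$, with $\eta$ pointing toward increasing $s$. The function $h=g_2-g_1$ satisfies $\partial_\lambda h(0,0)<0$, and $h(\cdot,0)$ has a nondegenerate critical point of index $j$ at $u=0$.
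\end{itemize}
The direct self-tangencies of a regular homotopy are generic if they occur at finitely many interior times, near each of which the homotopy is such a passage.
\end{definition}

For $j=0$ a new sphere of double points is born, and for $j=n$ one disappears. For $j=1$ two local pieces of the double locus become joined by a tube. The next result goes beyond Legendrian isotopy, so Theorem \ref{gks} does not suffice and we modify the filling by hand.

\begin{proposition}\label{prop:passage}
Suppose that $(\phi_\lambda)$ is a passage through a direct self-tangency of index $j\ne1$ and that $\phi_{-1}$ has a sheaf filling. Then $\phi_1$ has a sheaf filling supported within a bounded distance of the support of the given one.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to a standard move.} By the Morse lemma we may assume that $h(u,0)=|u_+|^2-|u_-|^2$, with $u_-\in\RR^j$, near the closure of an open ball $\DD\subset\RR^n$ centered at $0$. We take $\DD$ and $\delta$ so small that the closure of $Q=\DD\times[-\delta,\delta]$ meets only the two sheets, and $|g_i(\cdot,0)|<\delta/2$ on $\DD$. Let $\chi\ge0$ be a smooth, radial, radially nonincreasing function with compact support in $\DD$, equal to $1$ near $0$. Let $\phi_{\lambda,\mu}$ be obtained from $\phi_\lambda$ by replacing $g_1$ with $g_1+\mu\chi$.

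For small $(\lambda,\mu)$, the lift of $\phi_{\lambda,\mu}$ is injective unless the critical value $c(\lambda,\mu)$ of $h-\mu\chi$ near $u=0$ vanishes. Both partial derivatives of $c$ are negative at $(0,0)$. For small $\epsilon>0$, the segments from $(\pm\epsilon,0)$ to $(0,\pm\epsilon)$ thus avoid $\{c=0\}$. Hence $\phi_{\pm1}$ is Legendrian isotopic to $\phi_{0,\pm\epsilon}$. By Proposition \ref{prop:isotopy} it suffices to turn a sheaf filling $F$ of $\phi_{0,-\epsilon}$ into one of $\phi_{0,\epsilon}$ by a change over a compact set.

From now on $\lambda=0$. Put $a=g_1-\epsilon\chi$ and $a'=g_1+\epsilon\chi$, and let
$$
N=\{s=a\},\qquad Z=\{s\ge a\},\qquad Z'=\{s\ge a'\},\qquad U=\{u\in\DD:g_2(u)>a(u)\}.
$$
The set $\DD\setminus U=\{|u_+|^2+\epsilon\chi\le|u_-|^2\}$ is empty if $j=0$. If $j\ge2$ it is connected. Indeed, its points can be moved radially outward within it. On a sphere enclosing $\supp\chi$ it is the product of $\Sp^{j-1}$ and a closed ball, and beyond that sphere it is conical. In both cases
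\begin{equation}\label{vanish}
H^1(\DD;\kk_U)=\operatorname{coker}\big(H^0(\DD;\kk)\to H^0(\DD\setminus U;\kk)\big)=0 .
\end{equation}

\emph{Step 2: a morphism $\kk_Z\to F$ on the whole box.} Put $G=\RG_ZF$ near $Q$. There is a distinguished triangle
$$
F_{Z\setminus N}\longrightarrow G\longrightarrow G_N\xrightarrow{\ +1\ }.
$$
The stalks of $G$ along $N$ are $\mu_q(F)=\kk$, and the morphisms $\kk_Z\to F$ in \eqref{triangle} are local generators. So $G_N\cong\kk_N$. The obstruction to lifting its generator to $H^0(Q;G)$ lies in $H^1(Q;F_{Z\setminus N})$.

We compute this group with the proper projection $\varpi:Q\to\DD$. The stalk of $\mathrm R\varpi_*F_{Z\setminus N}$ at $u$ is the cohomology of $F$ on the segment $\{u\}\times[a(u),\delta]$ relative to its lower endpoint. If $u\notin U$, then \eqref{triangle} shows that $F$ is locally constant on this segment, and the stalk is zero. If $u\in U$, then $F$ is constant on $[a(u),g_2(u))$ and on $[g_2(u),\delta]$. The triangle \eqref{triangle} at $s=g_2(u)$ then shows that the stalk is $\kk$, in degree zero.

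Over $U$ the two sheets are disjoint and can be straightened simultaneously, so the direct image is locally constant there by (S2). Local systems of rank one over $\mathbb Z/2$ are trivial. Thus $\mathrm R\varpi_*F_{Z\setminus N}\cong\kk_U$, and the obstruction vanishes by \eqref{vanish}.

We obtain a morphism $\iota:\kk_Z\to F$ on $\Int Q$ that induces an isomorphism on $\mu_q$ at every point of $N$. By (S4), the nonzero covectors in the microsupport of its cone $C$ all belong to the second sheet.

\emph{Step 3: moving the first sheet.} The set $Z\setminus Z'$ has compact closure in $\Int Q$. So the composition $\kk_{Z\setminus Z'}\to\kk_Z\to F$ extends to a morphism on $X$. Let $F'$ be its cone. Off the closure of $Z\setminus Z'$ we have $F'\cong F$. On $\Int Q$ the octahedral axiom gives a distinguished triangle
$$
\kk_{Z'}\longrightarrow F'\longrightarrow C\xrightarrow{\ +1\ }.
$$
Therefore $\ms(F')\subset\Lambda_{\phi_{0,\epsilon}}\cup0$, and $F'$ is simple at the points of $\Lambda_{\phi_{0,\epsilon}}$ outside $Q$. By Proposition \ref{prop:simple}, a shift of $F'$ is a sheaf filling of $\phi_{0,\epsilon}$.
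\end{proof}

Recall that a folding is a finite succession of the moves in Definitions \ref{def:isotopy} and \ref{def:passage}, the latter with $j\ne1$.

\begin{corollary}\label{cor:folding}
Suppose that $\phi$ is a folding of an embedded hypersurface $\phi_0$. If $M$ is closed, then $\phi$ has a sheaf filling with compact support. If $X=\HH^{n+1}$ and $\Sp^n\setminus\partial_\infty\phi(M)$ is connected, then $\phi$ has a sheaf filling $F$ with $\partial_\infty\supp F=\partial_\infty\phi(M)$.
\end{corollary}

\begin{proof}
The images of $\phi$ and $\phi_0$ lie within a bounded distance of each other, so they have the same boundary at infinity. The image of $\phi_0$ separates $X$ into two components. In the closed case let $W$ be the closure of the bounded one. In the second case, each point of $\Sp^n\setminus\partial_\infty\phi(M)$ has a half-space neighborhood inside one component, and by connectedness it is always the same component. Let $W$ be the closure of the other.

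By Lemmas \ref{lem:domain} and \ref{lem:dual}, $\phi_0$ has a sheaf filling supported in $W$, whichever normal it carries. Now apply Propositions \ref{prop:isotopy} and \ref{prop:passage}, and recall that $\phi(M)\subset\supp F$.
\end{proof}

\subsection{Reflection}

Fix an oriented geodesic in $X$ and a totally geodesic hyperplane $P$ orthogonal to it. The translations along the geodesic identify $X$ with $P\times\RR$, with coordinates $(x',\tau)$. The level sets $P_t=\{\tau=t\}$ are totally geodesic hyperplanes orthogonal to $\partial_\tau$, and the reflection in $P_t$ is
$$
R_t(x',\tau)=(x',2t-\tau).
$$
For a hypersurface $\phi$ we put $f=\tau\circ\phi$ and $\nu=\langle\eta,\partial_\tau\rangle$. The next theorem is the heart of the paper. It recovers the two critical positions of the classical method, interior contact and boundary contact.

\begin{theorem}\label{reflection}
Suppose that $F$ is a sheaf filling of $\phi$ and that $t_*\in\RR$. Assume that $\supp F\cap\{\tau\ge t\}$ is compact for every $t>t_*$, and that $\nu<0$ on $\{f>t_*\}$. Then at least one of the following holds.
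\begin{itemize}
\item[(i)] There are $t>t_*$ and $q,q'\in M$ such that $R_t\phi(q)=\phi(q')$ and $R_t(Z_q)\subset Z_{q'}$ near this point.
\item[(ii)] For every $p\in M$ with $f(p)=t_*$ and $\nu(p)=0$, we have $R_{t_*}(Z_p)\cap\{\tau\le t_*\}\subset Z_p$ near $\phi(p)$.
\end{itemize}
\end{theorem}

\begin{proof}
We assume that (i) fails and prove (ii). We treat all the reflections at once on
$$
Y=\{(x',a,b)\in P\times\RR\times\RR:t>t_*\},\qquad\text{where }t=\frac{a+b}2 .
$$
Let $\alpha(x',a,b)=(x',a)$ and $\beta(x',a,b)=(x',b)$. These two points are mirror images in $P_t$. Put $O=\{a>b\}$ and $\Delta=\{a=b\}$, and define
$$
F_\alpha=\alpha^{-1}F,\qquad F_\beta=\beta^{-1}F,\qquad G=\rhom\big(F_\beta,(F_\alpha)_O\big).
$$
For $z\in Y$ and a complex $K$ defined near $z$, write $m_z(K)=(\RG_{\{t\le t(z)\}}K)_z$. By (S1), $m_z(K)=0$ unless $\ms(K)$ contains the covector $-dt=-\frac12(da+db)$ at $z$.

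\medskip
\emph{Step 1: $H^jm_z(G)=0$ for all $z\in Y$ and all $j\le1$.} This is clear outside $\overline O$. On $\overline O$ we have $a>t_*$. Denote by $\xi_a$ and $\xi_b$ the coefficients of $da$ and $db$ in a covector. By (S2) and the hypothesis on $\nu$, near $\overline O$ the nonzero covectors
\begin{itemize}
\item of $\ms(F_\alpha)$ have $\xi_a<0$ and $\xi_b=0$;
\item of $\ms(F_\beta)$ have $\xi_a=0$, and also $\xi_b<0$ where $b>t_*$;
\item of $\ms(\kk_O)$ are the positive multiples of $db-da$ along $\Delta$.
\end{itemize}
By (S3), the nonzero covectors of $\ms((F_\alpha)_O)$ have $\xi_a<0$ and $\xi_b\ge0$. None of them lies in $\ms(F_\beta)$, so $\ms(G)\subset\ms((F_\alpha)_O)-\ms(F_\beta)$. At a point $z\in\Delta$ we have $b>t_*$. Hence every covector of $\ms(G)$ at $z$ has $\xi_b\ge0$, and $m_z(G)=0$.

Now let $z\in O$, where $G=\rhom(F_\beta,F_\alpha)$. Pull back the triangles \eqref{triangle} at $\alpha(z)$ and $\beta(z)$. The vanishing we want is stable under extensions. So it suffices to prove it for $\rhom(K',K)$, where
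\begin{itemize}
\item $K$ is constant, or $K=\kk_S$ with $S=\alpha^{-1}(Z_q)$ and $\phi(q)=\alpha(z)$;
\item $K'$ is constant, or $K'=\kk_{S'}$ with $S'=\beta^{-1}(Z_{q'})$ and $\phi(q')=\beta(z)$.
\end{itemize}
In all cases $\ms(K)\cap\ms(K')\subset0$. If $K$ is constant, then $\xi_a=0$ on the microsupport of $\rhom(K',K)$. If $K'$ is constant, then $\xi_b=0$ on it. In both cases $m_z$ vanishes in every degree.

In the remaining case $\rhom(\kk_{S'},\kk_S)\cong\kk_{S\cap\Int S'}$ by (S3). The closed set $T=S\setminus\Int S'$ contains $z$, and there is an exact sequence
$$
0\longrightarrow\kk_{S\cap\Int S'}\longrightarrow\kk_S\longrightarrow\kk_T\longrightarrow0 .
$$
Since $m_z(\kk_S)=0$, we get
$$
H^jm_z(\kk_{S\cap\Int S'})\cong H^{j-1}m_z(\kk_T).
$$
The right side is zero for $j\le0$. For $j=1$ it is the space of germs at $z$ of locally constant functions on $T$ that are supported in $\{t\le t(z)\}$. It is nonzero only if $T\subset\{t\le t(z)\}$ near $z$. This would mean that $R_t(Z_q)\subset\Int Z_{q'}$ in a fixed neighborhood of $\beta(z)$, for all $t$ slightly larger than $t(z)$. Letting $t$ decrease to $t(z)$ would give (i). This completes Step 1.

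\medskip
\emph{Step 2: $H^1(Y;G)=0$.} The support of $G$ lies in $\overline O\cap\alpha^{-1}(\supp F)$. By the compactness hypothesis, $t:Y\to(t_*,\infty)$ is proper on it, and $K=\mathrm Rt_*G$ vanishes for large $t$. By proper base change and Step 1,
\begin{equation}\label{line}
H^j(\RG_{(-\infty,s]}K)_s=0\qquad\text{for all }s>t_*\text{ and }j\le1 .
\end{equation}
We show by induction on $j\le1$ that $H^j((s_0,\infty);K)=0$ for all $s_0\ge t_*$. This holds for very negative $j$, since $K$ is bounded. Assume it in degree $j-1$, and let $\theta\in H^j((s_0,\infty);K)$. Let $s$ be the infimum of the $s'\ge s_0$ such that $\theta$ vanishes on $(s',\infty)$.

The $\lim^1$ term in the Milnor sequence is zero by the induction hypothesis, so $\theta$ vanishes on $(s,\infty)$. Suppose that $s>s_0$. By \eqref{line}, the restriction $H^j([s,\infty);K)\to H^j((s,\infty);K)$ is injective. So $\theta$ vanishes on $[s,\infty)$, and hence on $(s-\epsilon,\infty)$ for some $\epsilon>0$. This contradicts the choice of $s$. Thus $s=s_0$ and $\theta=0$.

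\medskip
\emph{Step 3: the reflection morphism.} Since $\alpha=\beta$ on $\Delta$, there is a canonical morphism $F_\beta\to(F_\beta)_\Delta=(F_\alpha)_\Delta$. Consider the distinguished triangle
$$
(F_\alpha)_O\longrightarrow(F_\alpha)_{\overline O}\longrightarrow(F_\alpha)_\Delta\xrightarrow{\ +1\ }.
$$
By Step 2, $\Hom(F_\beta,(F_\alpha)_O[1])=H^1(Y;G)=0$. So the canonical morphism lifts to $F_\beta\to(F_\alpha)_{\overline O}$. We restrict the lift to a level set of $t$ in $\overline O$, which $\beta$ identifies with the half-space $\{\tau\le t\}$. For every $t>t_*$ this gives a morphism
$$
\sigma_t:F|_{\{\tau\le t\}}\longrightarrow(R_t^{-1}F)|_{\{\tau\le t\}}
$$
whose restriction to $P_t$ is the identity.

\medskip
\emph{Step 4: from the morphism to an inclusion.} Let $f(p)=t_*$ and $\nu(p)=0$. Choose coordinates $(u,s)\in\RR^{n-1}\times\RR$ on $P$ in which
$$
Z=Z_p=\{s\ge g(u,\tau)\},
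$$
where $g$ and $dg$ vanish at $(0,t_*)$. Choose $\epsilon$ so small that, on the box $|u|,|s|,|\tau-t_*|<3\epsilon$, we have $|g|<\epsilon$ and the morphisms $\iota,\pi$ of Lemma \ref{lem:isolate} are defined. For $t_*<t<t_*+\epsilon$ we work on the half-box
$$
Q_t=\{|u|<3\epsilon,\ |s|<3\epsilon,\ t-\epsilon<\tau\le t\}.
$$
Put $Z^t=R_t(Z)\cap Q_t$ and consider the composition
$$
\omega:\ \kk_Z\xrightarrow{\ \iota\ }F\xrightarrow{\ \sigma_t\ }R_t^{-1}F\xrightarrow{\ R_t^{-1}\pi\ }\kk_{Q_t\setminus Z^t}[1].
$$
On the face $Q_t\cap P_t$ it restricts to $\delta_Z$. This restriction is nonzero, because the face is connected and $Z$ meets it in a nonempty proper subset. So $\omega\ne0$.

On the other hand $Q_t$ and $Q_t\setminus Z$ are contractible, so $\Hom(\kk_Z,\kk_{Q_t}[1])=H^1(Q_t,Q_t\setminus Z;\kk)=0$. By the triangle $\kk_{Z^t}\to\kk_{Q_t\setminus Z^t}[1]\to\kk_{Q_t}[1]$, the morphism $\omega$ factors through a nonzero morphism $\kk_Z\to\kk_{Z^t}$. Such a morphism is a nonzero locally constant function on $Z^t$ with support in $Z$. As $Z^t$ is connected, $Z^t\subset Z$. In other words,
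$$
g(u,2t-\tau)\ge g(u,\tau)\qquad\text{for }|u|<3\epsilon,\ t-\epsilon<\tau\le t .
$$
Since $\epsilon$ does not depend on $t$, we may let $t$ decrease to $t_*$. This gives (ii).
\end{proof}

\section{Elliptic Problems}\label{sec:elliptic}

We now combine Theorem \ref{reflection} with the maximum principle. We first derive a general reflection principle, and then apply it to closed hypersurfaces, to hypersurfaces with one point at infinity, and to hypersurfaces whose boundary at infinity lies in an equator.

\subsection{Elliptic Weingarten Equations}\label{sec:equations}

Let $\W$ be a smooth symmetric function on an open symmetric set $\Gamma\subset\RR^n$, such that
\begin{equation}\label{w1}
\frac{\partial\W}{\partial\kappa_i}>0\quad\text{in }\Gamma,
\end{equation}
\begin{equation}\label{w2}
\W(\kappa)<\W(\kappa')\quad\text{whenever }\kappa,\kappa'\in\Gamma,\ \kappa\ne\kappa'\text{ and }\kappa_i\le\kappa_i'\text{ for all }i .
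\end{equation}
Condition \eqref{w2} follows from \eqref{w1} if $\Gamma$ is convex, or if $\Gamma+[0,\infty)^n\subset\Gamma$. A hypersurface is \emph{elliptic Weingarten} if, for such a pair $(\W,\Gamma)$ and a constant $c$,
\begin{equation}\label{weingarten}
(\kappa_1,\dots,\kappa_n)\in\Gamma\quad\text{and}\quad\W(\kappa_1,\dots,\kappa_n)=c\quad\text{on }M .
\end{equation}
No concavity, homogeneity or uniform ellipticity is required. Reversing the normal replaces $\W(\kappa)$ by $-\W(-\kappa)$, which satisfies the same conditions. The following tangency principle is classical (cf. \cite{A,Ko}). We include the argument because $\Gamma$ need not be convex and the hypersurfaces are immersed.

\begin{lemma}\label{lem:tangency}
Suppose that $\phi$ and $\phi'$ satisfy the same equation \eqref{weingarten} and that $\hat\phi(q)=\hat\phi'(q')$. Let $Z$ and $Z'$ be the corresponding closed sides. Assume that one of the following holds near the common point.
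\begin{itemize}
\item[(a)] $Z'\subset Z$.
\item[(b)] $\phi'$ is the mirror image of $\phi$ in a hyperplane containing $\phi(q)$ and $\eta(q)$, $q'=q$, and $Z'\subset Z$ on one side of the hyperplane.
\end{itemize}
Then $L_\phi=L_{\phi'}$.
\end{lemma}

\begin{proof}
Write $Z=\{s\ge g\}$ and $Z'=\{s\ge g'\}$ in normal coordinates at the common point, and put $w=g'-g$. Then $w$ and $dw$ vanish at the origin, and we claim that its Hessian does too.

In case (a) the second fundamental forms are ordered, and hence so are their eigenvalues. By \eqref{w2} the eigenvalues agree, and then so do the forms. In case (b), $w$ is odd in the coordinate $x_1$ normal to the hyperplane. Its quadratic part is thus $x_1\ell(x_2,\dots,x_n)$ with $\ell$ linear. Since $w\ge0$ on a half-ball, $\ell=0$.

The $2$-jets of $g$ and $g'$ are therefore close near the origin, and the segment joining them stays in the domain of the equation. By \eqref{w1}, $w$ solves a linear homogeneous elliptic equation with smooth coefficients there. The strong maximum principle in case (a), or the Hopf boundary lemma in case (b), gives $w\equiv0$ near the origin.

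So the set of points of $M$ whose oriented sheet coincides with an oriented sheet of $\phi'$ is nonempty. It is clearly open. Let $p_i\to p$ be a sequence in it, with corresponding points $p_i'$. By properness we may assume that $p_i'\to p'$. The sheets at $p$ and $p'$ then agree on open sets accumulating at $\phi(p)$, so their $2$-jets agree at $\phi(p)$. Their difference again solves a linear elliptic equation near that point, and it vanishes by unique continuation \cite{Aro}. The set is thus closed, and $L_\phi\subset L_{\phi'}$. The same argument gives the reverse inclusion.
\end{proof}

\begin{theorem}[General Reflection Principle]\label{principle}
Suppose that $\phi$ is an elliptic Weingarten hypersurface with a sheaf filling $F$. Let $-\infty\le t_0<\infty$, and assume that $\supp F\cap\{\tau\ge t\}$ is compact for every $t>t_0$. If $\nu$ vanishes at some point of $\{f\ge t_0\}$, then $L_\phi$ is invariant under $R_t$ for some real $t\ge t_0$. If moreover $M$ is noncompact, then $t=t_0$; in particular $t_0$ is finite.
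\end{theorem}

\begin{proof}
By Lemma \ref{lem:isolate} and properness, $\{f\ge t\}$ is compact for $t>t_0$. A zero of $\nu$ is not a critical point of $f$. So $f$ takes values greater than $t_0$, and it attains its maximum $t_1>t_0$ at a point $q_1$. By Lemma \ref{lem:dual} we may reverse the normal if necessary, and assume that $\nu(q_1)<0$. Then all $\kappa_i(q_1)\ge0$, since $P_{t_1}$ is totally geodesic.

Let $t_*\ge t_0$ be the supremum of $f$ on $\{\nu\ge0\}$. It is a real number. We claim that there is a point $p$ with $f(p)=t_*$ and $\nu(p)=0$. If $t_*=t_0$, take the given zero of $\nu$. If $t_*>t_0$, the supremum is attained at some $p$. Suppose that $\nu(p)>0$. Then $p$ is a local maximum of $f$, and all $\kappa_i(p)\le0$. By \eqref{w2}, $\kappa(p)=\kappa(q_1)=0$. So the hyperplane $P_{t_1}$ satisfies the same equation as $\phi$, and Lemma \ref{lem:tangency}(a) at $q_1$ gives $\phi(M)=P_{t_1}$. This is impossible, since $\{f\ge t_1\}$ is compact. The claim follows.

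Now Theorem \ref{reflection} applies. In case (i), Lemma \ref{lem:tangency}(a) shows that $L_\phi$ is invariant under $R_t$ for some $t>t_*$. In case (ii), Lemma \ref{lem:tangency}(b) at $p$ shows that it is invariant under $R_{t_*}$.

Finally, if $\phi(M)$ is invariant under $R_t$ with $t>t_0$, then both of its halves are compact, and so is $M$.
\end{proof}

\subsection{Alexandrov Theorem}

\begin{proof}[Proof of Theorem \ref{general}(a)]
By Lemma \ref{lem:isolate}, $M$ is closed. Let $o$ be the center of the smallest ball containing $\phi(M)$. Take any geodesic through $o$ and the associated splitting $X=P\times\RR$. The function $\nu$ has a zero, for otherwise the projection $M\to P$ would be a local diffeomorphism from a closed manifold to a connected noncompact one. By Theorem \ref{principle} with $t_0=-\infty$, the set $\phi(M)$ is symmetric about some $P_t$. This symmetry fixes $o$, so $P_t$ passes through $o$.

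Thus $\phi(M)$ is symmetric about every hyperplane through $o$, and it is a union of spheres centered at $o$. Being connected and of measure zero, it is a single sphere. Then $\phi$ is a covering of this sphere, and hence a diffeomorphism onto it, as $n\ge2$.
\end{proof}

\begin{proof}[Proofs of Theorems \ref{main} and \ref{index}]
By Corollary \ref{cor:folding} and Theorem \ref{general}(a), a closed elliptic Weingarten hypersurface that is a folding of an embedded one is a round sphere. This contains the nontrivial direction of Theorem \ref{main}. A regular homotopy with no direct self-tangency lifts to a Legendrian isotopy. One whose direct self-tangencies are generic and of index different from one is a folding. This gives Theorem \ref{index}.
\end{proof}

With Proposition \ref{prop:simple} we also obtain a statement about the Legendrian lift alone.

\begin{corollary}
Suppose that $\phi$ is a closed elliptic Weingarten hypersurface with injective lift, other than a round sphere. Then no compactly supported $F\in D^b(X)$ with $\ms(F)\subset\Lambda_\phi\cup0$ is simple along $\Lambda_\phi$.
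\end{corollary}

\subsection{Bernstein Theorem}

\begin{proof}[Proofs of Theorem \ref{general}(b) and Theorem \ref{bernstein}]
By Corollary \ref{cor:folding} it suffices to prove the former. Use the upper half-space model with $\partial_\infty\supp F=\{\infty\}$. For $\zeta\in\RR^n\times\{0\}$, the hyperplanes orthogonal to the vertical geodesic over $\zeta$ are the hemispheres centered at $\zeta$. We take $\tau=-\log|x-\zeta|$. The sets $\{\tau\ge t\}$ are Euclidean half-balls, so they meet $\supp F$ in compact sets.

Since $M$ is noncompact, Theorem \ref{principle} with $t_0=-\infty$ shows that $\nu$ has no zero. In terms of the Euclidean inner product,
$$
\eta(q)\cdot(\phi(q)-\zeta)\ne0\qquad\text{for all }q\in M\text{ and all }\zeta\in\RR^n\times\{0\}.
$$
For fixed $q$ this is an affine function of $\zeta$ without zeros, so $\eta(q)$ is vertical. Hence $\phi$ maps $M$ into a horizontal horosphere. Being a proper local diffeomorphism, it is a diffeomorphism onto it.
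\end{proof}

\begin{remark}
Properness alone is not enough. In the upper half-space model of $\HH^3$, the well-known surface
$$
(x,\sigma)\longmapsto(x,\ 2\tanh\sigma-\sigma,\ 2\operatorname{sech}\sigma)
$$
is properly immersed, has principal curvatures $1\pm2\operatorname{sech}^2\sigma$, and has a single point at infinity. By Theorem \ref{bernstein} it is not a folding of any embedded surface.
\end{remark}

\subsection{General Symmetry}

\begin{proof}[Proof of Theorem \ref{general}(c)]
Choose a splitting $X=P\times\RR$ with $P_0=P$. For $t>0$, the sets $\{\pm\tau\ge t\}$ do not accumulate at $\partial_\infty P$, so they meet $\supp F$ in compact sets. If $\nu$ has a zero, apply Theorem \ref{principle} with $t_0=0$, to $\tau$ or to $-\tau$ according to the sign of $f$ at that zero. As $M$ is noncompact, $L_\phi$ is invariant under $R_0$.

Suppose that $\nu$ has no zero. The function $f$ is bounded, so the projection $M\to P$ is a proper local diffeomorphism. Hence $\phi$ is an embedded graph over $P$. The complex $F$ is locally constant on each side of this graph and vanishes where $|\tau|$ is large. So it vanishes on both sides. At a point of the graph, \eqref{triangle} then gives $E\cong\kk[1]$ from one side and $E\cong0$ from the other. This is a contradiction.
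\end{proof}

\begin{proof}[Proof of Theorem \ref{symmetry}]
A proper closed subset of $\partial_\infty P$ has connected complement in $\Sp^n$. The first assertion thus follows from Corollary \ref{cor:folding} and Theorem \ref{general}(c). When there are two points at infinity, it applies to every hyperplane containing the geodesic that joins them. The reflections in these hyperplanes generate all rotations about the geodesic.
\end{proof}

We conclude by returning to conformal metrics. For smooth curvature functions, the reflection symmetry proved in \cite[Section 4.4]{BEQ} is now a special case, with no need to unfold the hypersurface and no regularity of $\partial\Omega$.

\begin{corollary}
Suppose that $n\ge3$ and that $\Omega\subset\Sp^n$ is a domain whose complement is a nonempty subset of an equator. Let $g=e^{2\rho}g_{\Sp^n}$ be a metric on $\Omega$ with Schouten tensor bounded from above and $\rho\to+\infty$ at $\partial\Omega$. Assume that the eigenvalues of the Schouten tensor lie in $\Gamma$ and satisfy $\W(\lambda_1,\dots,\lambda_n)=c$, where $(\W,\Gamma)$ satisfies \eqref{w1} and \eqref{w2}. Then $g$ is invariant under the reflection in the equator.
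\end{corollary}

\begin{proof}
After rescaling $g$, and $(\W,\Gamma)$ accordingly, we have $\lambda_i<\frac12$. By \eqref{relation}, $\lambda_i$ is a smooth function of $\kappa_i$ with negative derivative. So the hypersurface $\phi=\phi_0$ of \eqref{epstein} is elliptic Weingarten, for the function $-\W(\lambda(\kappa))$. By Proposition \ref{prop:support} and Theorem \ref{general}(c), $L_\phi$ is invariant under the reflection. Hence so is the image of $\phi+\eta=e^\rho(1,x)$, and therefore so is $\rho$.
\end{proof}

\end{document}
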